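\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bg}{\mathbf{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title{Width and splitting of expanding vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We show that an expanding solution of the vacuum Einstein equations can split along a torus, on a closed $3$-manifold whose topology calls for no such cut. There are two steps. We attach a width to a neck and compare it with an energy. We then bound the rate of change of that energy and find that the width, measured at the scale of the expansion, decays like a power of time.

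Rescale the closed slices of an expanding vacuum spacetime by the Hubble time. Anderson \cite{An} and Fischer--Moncrief \cite{FM} proposed that at late times the slices decompose into hyperbolic pieces and collapsing pieces, much as they do under Ricci flow. A basic test case is $M=\Sigma\times S^1$, where $\Sigma$ has genus at least two. Its geometric decomposition has no tori, and each hyperbolic metric $h$ on $\Sigma$ gives a flat spacetime $-dt^2+t^2h+d\theta^2$. Choquet-Bruhat and Moncrief \cite{CBM}, \cite{CB} proved that small circle-invariant perturbations of such a spacetime are future complete, with the conformal structure of $\Sigma$ staying in a compact set. How small the perturbation must be depends on $h$. Outside this regime the long-time behavior is an open problem; see \cite{M2}.

In particular, as far as we know, it has not been decided whether an expanding vacuum spacetime on $M$ must stay in one piece, that is, have diameter $O(t)$ and a conformal structure that does not degenerate. The diameter bound is a hypothesis in Lott's description of collapsed rescaling limits, \cite{L2}.\footnote{The parallel question for Ricci flow is raised in \cite{L1} and \cite{Ba}.} We answer the question in the negative. Our spacetimes are future complete, have curvature $O(t^{-2})$, and start arbitrarily close to flat ones. Their diameter grows like $t\log t$, and their rescaled slices break into two hyperbolic surfaces with cusps. The mechanism is the following:

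\vskip2mm
\begin{center}
\parbox{0.85\textwidth}{Suppose that the length of the circle factor differs by a fixed small amount on the two sides of a very thin neck. Then the logarithm of this length becomes almost harmonic and is far from conformal. This shears the neck and makes it thinner, at a relative rate that does not depend on how thin it already is.}
\end{center}
\vskip2mm

The scheme resembles the proof of finite extinction by Colding and Minicozzi, \cite{CM}. They measure a width by energy instead of area, tighten until the maps that realize it are almost harmonic, and estimate its derivative along the flow from those maps and the Gauss--Bonnet theorem. To rule out loss of energy, they show in their Appendix B that an almost harmonic map on a long cylinder is far from conformal. In their setting it follows that necks carry no energy. Here the neck does carry energy, and the same phenomenon drives it. The tightening is done for us by the damping in a wave equation.

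Several ideas are borrowed. Our monotone energy is a version of Moncrief's reduced Hamiltonian, \cite{M1}, and the use of corrected energies follows \cite{CBM} and \cite{AM}. The integral of $|\nabla u|^4$ appears as a dissipation term for warped product Ricci flows in \cite{LS}, and the Hopf differential moves collars in the flow studied in \cite{RTZ}. Reiris \cite{Re} found a non-compact vacuum model for a torus neck between two hyperbolic cusps. We know of no earlier vacuum spacetime with closed slices that has been shown to break into several hyperbolic pieces.

\section{Width and splitting}

Fix a closed oriented surface $\Sigma$ and a simple closed curve $\gamma$ that separates it into two pieces $\Sigma_\pm$ of positive genus. Fix also a complete hyperbolic metric $h_\infty$ of finite area on $\Sigma\setminus\gamma$. Cutting off the two cusps along horocycles gives compact cores $P_\pm\subset\Sigma_\pm$. Set $P=P_+\cup P_-$. The closure $A$ of $\Sigma\setminus P$ is an annulus, which we call the \emph{neck}.

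The positive constants $c$ and $C$ depend only on these choices and may change from line to line. The parameter $\delta>0$ is small, depending on the same choices. Integrals are over $\Sigma$, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{Width}

The \emph{width} $W$ of a metric $h$ on $\Sigma$ is the least length of a closed curve homotopic to $\gamma$. We call $h$ a \emph{neck metric} if its Gauss curvature $K$ satisfies $|K+1|\le 1/2$, if $h_\infty/2\le h\le 2h_\infty$ on $P$, and if $W$ is less than a small fixed constant.

A smooth function $f$ is a \emph{$\delta$-sweepout} if $f\ge\delta/2$ on $P_+$ and $f\le-\delta/2$ on $P_-$. Its level sets then sweep across the neck. The next proposition, proven in Appendix \ref{a:eq}, says that the energy of an almost harmonic sweepout of size $\delta$ is comparable to $\delta^2W$.

\begin{Pro}\label{p:eq}
If $h$ is a neck metric and $f$ is a $\delta$-sweepout, then
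\begin{align}
c\,\delta^2W&\le\int|\nabla f|^2\le CW\|f\|^2+C\|\Delta f\|^2\,,\label{e:eq}\\
c\,\delta^4W&\le\int|\nabla f|^4\,.\label{e:hopf}
\end{align}
\end{Pro}

The trace-free part of $df\otimes df$ is the Hopf differential, and its squared norm is $|\nabla f|^4/2$. Thus \eqref{e:hopf} says that such a sweepout fails to be conformal by an amount proportional to its energy, however small $W$ is.

\subsection{Splitting}

We consider polarized metrics on $[1,\infty)\times M$, where $M=\Sigma\times S^1$ and $S^1=\mathbb R/\mathbb Z$, of the form
\begin{equation}\label{e:metric}
\bg=e^{-2u}\,(-dt^2+t^2h)+e^{2u}\,d\theta^2\,.
\end{equation}
Here $u$ is a function and $h$ is a metric on $\Sigma$, both depending on $\tau=\log t$. Let $W(\tau)$ be the width of $h(\tau)$. Then $t\,W$ is the least area of a circle-invariant torus homotopic to $\gamma\times S^1$ in the slice at time $t$. In the flat spacetimes, $W$ is constant.

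\begin{Thm}\label{t:main}
For each small $\delta>0$ there is a non-empty open set of smooth polarized vacuum data on $M$ whose future developments have the form \eqref{e:metric} for all $t\ge1$ and satisfy the following.
\begin{enumerate}
\item The spacetime is future causally geodesically complete. Moreover $|u|\le C\delta$, and the curvature of $\bg$ is at most $C\delta\,t^{-2}$ in orthonormal frames adapted to the slices.
\item $c\,t^{-C\delta^2}\le W(\tau)/W(0)\le C\,t^{-c\delta^2}$.
\item With base point in $P_\pm$, the surfaces $(\Sigma,h(\tau))$ converge in the pointed Gromov--Hausdorff sense to a complete hyperbolic metric of finite area on $\Sigma_\pm$. The function $u$ converges there to a constant $u_\pm$, with $u_-<0<u_+$.
\item Every sufficiently late slice has a point where $R_{abcd}R^{abcd}\le-c\,\delta^2\,t^{-4}$.
\end{enumerate}
\end{Thm}

Openness refers to the $C^\infty$ topology on polarized solutions of the constraint equations. We make no claim about other perturbations. The set contains data that are within $C_k\delta$, in $C^k$, of the data of a flat spacetime; see Lemma \ref{l:data}. By (4), a scalar invariant detects that the spacetime does not become flat at the scale of the expansion.

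The questions in the introduction are usually posed for slices of constant mean curvature, and the conclusion carries over to these.

\begin{Cor}\label{c:cmc}
Each spacetime in Theorem \ref{t:main} is foliated, for large $T$, by closed Cauchy hypersurfaces $M_T$ of constant mean curvature $2/T$. In frames adapted to $M_T$ the spacetime curvature is $O(T^{-2})$, and
\begin{equation}\label{e:diam}
c\,\delta^2\,T\log T\le\diam M_T\le C\,\delta^2\,T\log T\,.
\end{equation}
The slice $M_T$ contains a torus isotopic to $\gamma\times S^1$ of area at most $CT^{1-c\delta^2}$. Likewise, the quotient metric $-dt^2+t^2h$ has a constant mean curvature foliation at late times, and the conformal structures of its leaves eventually leave every compact subset of moduli space.
\end{Cor}

The last foliation is the one used in \cite{CBM}. So the compactness of the conformal structure proven there fails for some complete solutions, and it does not follow from any smallness condition in $C^k$ that is uniform over moduli space.

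\subsection{The equations}

The metric \eqref{e:metric} is vacuum if and only if $g=-dt^2+t^2h$ satisfies $\Ric_g=2\,du\otimes du$ and $\Box_gu=0$. A prime will denote $\partial_\tau$, and $\nabla$, $\Delta$ and all norms refer to $h$. Put $v=u'$ and define the self-adjoint endomorphism $B$ by $h'=2h(B\,\cdot,\cdot)$. Write
\[
b=\Tr B\,,\qquad B^\circ=B-\tfrac b2\,I\,,\qquad w=|\nabla u|^2\,,\qquad
\Theta=\nabla u\otimes du-\tfrac w2\,I\,.
\]

The slices of $g$ have shape operator $S=(I+B)/t$ and geodesic unit normal $n=\partial_t$. Hence $\partial_tS+S^2=-R(\cdot,n)n$. The trace of $R(\cdot,n)n$ is $\Ric_g(n,n)$. Since $g$ is three-dimensional, its trace-free part is minus that of the restriction of $\Ric_g$ to the slice. Together with the wave equation, this gives
\begin{equation}\label{e:flow}
v'=\Delta u-(1+b)\,v\,,\qquad B'=-B-B^2-v^2I+2\,\Theta\,.
\end{equation}
The Gauss and Codazzi equations are the constraints
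\begin{equation}\label{e:con}
K=-\det(I+B)+v^2+w\,,\qquad \dv B-db=2v\,du\,.
\end{equation}
We will also use the trace and the trace-free part of the equation for $B$:
\begin{equation}\label{e:parts}
b'=-b-\tfrac12b^2-|B^\circ|^2-2v^2\,,\qquad (B^\circ)'=-(1+b)B^\circ+2\,\Theta\,.
\end{equation}

Smooth data $(h,B,u,v)$ satisfying \eqref{e:con} have a vacuum development by \cite{CBG}. By uniqueness it inherits the circle action and the reflection $\theta\to-\theta$. Gaussian coordinates for $g$ then give a smooth solution of \eqref{e:flow} and \eqref{e:con} for a short time.

\subsection{Tight sweepouts}

Collect the unknowns into $U=(du,v,B)$, and set
\[
X=\sup_\Sigma|U|\,,\qquad \cE_k=\sum_{j\le k}\|\nabla^jU\|^2\,.
\]
The constant $\Lambda$ below depends only on our fixed choices and is specified in Lemma \ref{l:data}.

\begin{Def}\label{d:adm}
A solution of \eqref{e:con} at $\tau=0$ is \emph{admissible} if $|u|<2\delta$ everywhere, $|u\mp\delta|<\delta/4$ on $P_\pm$, $\frac23h_\infty<h<\frac32h_\infty$ on $P$, and
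\[
X<\Lambda\delta\,,\qquad \cE_3<\Lambda\delta^2W\,,\qquad W<\delta^9\,.
\]
Its evolution is \emph{controlled} on $[0,\tau_1]$ if at each time $\tau$ in this interval:
\begin{enumerate}
\item[(C1)] $X\le\delta^{1/2}$ and $\cE_3\le\delta^{3/2}W$.
\item[(C2)] $h_\infty/2\le h\le2h_\infty$ on $P$.
\item[(C3)] $W\le\delta$ and $\int_0^\tau\sqrt{W(s)}\,ds\le\delta^2$.
\end{enumerate}
\end{Def}

Admissibility is an open condition. By \eqref{e:con} we have $|K+1|\le CX$, so a controlled $h$ is a neck metric. The next result, proven in Section \ref{s:tight}, says that the evolution keeps $u$ a sweepout and pulls it tight.

\begin{Thm}\label{t:tight}
If the evolution of admissible data is controlled on $[0,\tau_1]$, then on this interval:
\begin{enumerate}
\item[(T1)] $u$ is a $\delta$-sweepout, and $\frac35h_\infty\le h\le\frac53h_\infty$ on $P$.
\item[(T2)] $\cE_3\le C\delta^2W$ and $|u|+|U|+|\nabla U|\le C\delta$.
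\item[(T3)] $\|\Delta u\|^2+\|v\|^2+\|\nabla v\|^2\le C\,(e^{-c\tau}+\delta)\,\delta^2W$.
\end{enumerate}
\end{Thm}

\subsection{The rate of change of the width}

We differentiate an energy that is comparable to $W$, rather than $W$ itself.

\begin{Pro}\label{p:rate}
Under the hypotheses of Theorem \ref{t:tight}, there is a function $\cW$ on $[0,\tau_1]$ with $cW\le\cW\le CW$ and
\begin{equation}\label{e:rate}
\cW'\le\delta^2\,(-c+Ce^{-c\tau})\,\cW\,.
\end{equation}
\end{Pro}

\begin{proof}
Let $E=\int\,(v^2+w+\frac12|B^\circ|^2)$. By (T1), (T2) and \eqref{e:eq},
\begin{equation}\label{e:EW}
c\,\delta^2W\le E\le C\delta^2W\,.
\end{equation}
Since $\det(I+B)=(1+b/2)^2-\frac12|B^\circ|^2$, the first constraint and the Gauss--Bonnet theorem give
\[
E=2\pi\chi(\Sigma)+\int(1+b/2)^2\,.
\]
The area form has logarithmic derivative $b$. Therefore \eqref{e:parts} yields
\begin{equation}\label{e:mono}
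E'=-\int(2+b)\left(v^2+\tfrac12|B^\circ|^2\right)\le-\tfrac12\|B^\circ\|^2\,.
\end{equation}

It remains to see that the Hopf differential keeps $B^\circ$ from being too small. Put $J=\int\Tr(B^\circ\Theta)$. Using \eqref{e:parts} and $2\Tr\Theta^2=w^2$, we get
\[
J'=\int\left(w^2-\Tr(B^\circ\Theta)+\Tr(B^\circ\Theta')\right).
\]
Now $|\Theta'|\le C\,(|\nabla u|\,|\nabla v|+|B|\,w)$ and $X\le C\delta$. So, for some constant $C_1\ge1$,
\begin{equation}\label{e:J}
J'\ge\tfrac12\int w^2-C_1\|B^\circ\|^2-C\delta^2\|\nabla v\|^2\,.
\end{equation}
Define $\cW=\delta^{-2}\,(E-J/(2C_1))$. As $|J|\le CXE$, it is comparable to $W$ by \eqref{e:EW}. The terms in $\|B^\circ\|^2$ from \eqref{e:mono} and \eqref{e:J} cancel. Hence \eqref{e:hopf} and (T3) give
\[
\cW'\le-c\,\delta^{-2}\int w^2+C\|\nabla v\|^2\le-c\,\delta^2W+C\,(e^{-c\tau}+\delta)\,\delta^2W\,.
\]
For small $\delta$ this is \eqref{e:rate}.
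\end{proof}

\begin{proof}
(of Theorem \ref{t:main}: existence and part (2).)
We take the open set of admissible data, which is non-empty by Lemma \ref{l:data}. At $\tau=0$, conditions (C1)--(C3) hold with strict inequalities. Suppose that they hold on $[0,\tau_1]$. Integrating \eqref{e:rate} gives
\begin{equation}\label{e:decay}
W(\tau)\le C\,W(0)\,e^{-c\delta^2\tau}\,.
\end{equation}
Thus $W\le C\delta^9$ and $\int_0^\tau\sqrt W\le C\delta^{5/2}$, so (C3) is strict at $\tau_1$. By (T1) and (T2), so are (C1) and (C2). It follows that the solution is controlled for as long as it exists. In particular $X\le1$, and Lemma \ref{l:cont} shows that it exists for all $\tau\ge0$.

The upper bound in (2) is \eqref{e:decay}. For the lower bound, \eqref{e:flow} and (T2) give $|B'+B|\le C\delta^2$, so $|B|\le C\delta e^{-\tau}+C\delta^2$. Since $h'=2h(B\,\cdot,\cdot)$, the function $\log W$ is locally Lipschitz and
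\begin{equation}\label{e:lip}
|(\log W)'|\le\sup_\Sigma|B|\,.
\end{equation}
Integrating this gives (2). Parts (1), (3) and (4) are proven in Section \ref{s:geom}.
\end{proof}

\section{Tightening by the wave equation}\label{s:tight}

The injectivity radius of $h$ tends to zero, so the estimates must not depend on it. We use two inequalities of Hamilton (\cite{Ha}, corollaries 12.6 and 12.7). For any tensor $Y$ on a closed manifold and $0<i<k$,
\begin{equation}\label{e:ham}
\begin{aligned}
\|\nabla^iY\|_{L^{2k/i}}&\le C_k\,\|Y\|_{L^\infty}^{1-i/k}\,\|\nabla^kY\|^{i/k}\,,\\
\|\nabla^iY\|&\le C_k\,\|Y\|^{1-i/k}\,\|\nabla^kY\|^{i/k}\,,
\end{aligned}
\end{equation}
where $C_k$ depends only on $k$ and the dimension.

\subsection{Higher derivatives}

Assume in this subsection only that $X\le1$. By \eqref{e:ham} and H\"older's inequality, a product of $r\ge1$ factors $\nabla^iU$, with $k$ derivatives in total, has $L^2$ norm at most $C_{k,r}X^{r-1}\|\nabla^kU\|$. Let $Q_k$ denote any tensor with $\|Q_k\|\le C_kX\|\nabla^kU\|$. The time derivative of the connection is linear in $\nabla B$, so \eqref{e:flow} gives
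\begin{equation}\label{e:diff}
\begin{aligned}
(\nabla^{k+1}u)'&=\nabla^{k+1}v+Q_k\,,\\
(\nabla^kv)'&=\nabla^k\Delta u-\nabla^kv+Q_k\,,\\
(\nabla^kB)'&=-\nabla^kB+Q_k\,.
\end{aligned}
\end{equation}

\begin{Lem}\label{l:high}
For every $k$ we have $\cE_k'\le C_k\cE_k$. If $X$ is less than a fixed small constant, then $G=\|\nabla^3U\|^2+\int\langle\nabla^3u,\nabla^3v\rangle$ satisfies
\begin{equation}\label{e:G}
G'\le-\tfrac12G+C\cE_0\,,\qquad c\,\cE_3-C\cE_0\le G\le C\cE_3\,.
\end{equation}
\end{Lem}

\begin{proof}
For $k\ge1$, the difference $\nabla^k\Delta u-\Delta\nabla^ku$ is a sum of contractions of $\nabla^iK\otimes\nabla^jdu$ with $i+j=k-1$. By \eqref{e:con}, $K$ is a polynomial in $U$. Hence the $L^2$ norm of this difference is at most $C_k\sqrt{\cE_{k-1}}$.

Integrate by parts in \eqref{e:diff}. The terms of top order cancel, leaving
\begin{align*}
\left(\|\nabla^kU\|^2\right)'&=-2\|\nabla^kv\|^2-2\|\nabla^kB\|^2+\mathrm{Err}\,,\\
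\Big(\int\langle\nabla^ku,\nabla^kv\rangle\Big)'&=\|\nabla^kv\|^2-\|\nabla^{k+1}u\|^2+\mathrm{Err}\,,
\end{align*}
where $|\mathrm{Err}|\le C_k\,(X\cE_k+\sqrt{\cE_k\cE_{k-1}})$. The error includes the terms from the variation of the metric. In the second line it also includes $\int\langle\nabla^ku,\nabla^kv\rangle$, which is at most $\sqrt{\cE_k\cE_{k-1}}$ in absolute value. The first line holds for $k=0$ as well, with $\cE_{-1}=0$. This gives the first claim.

Adding the two lines for $k=3$ gives $G'\le-\|\nabla^3U\|^2+\mathrm{Err}$. By \eqref{e:ham}, $\cE_2\le\epsilon\|\nabla^3U\|^2+C_\epsilon\cE_0$ for every $\epsilon>0$. So for small $X$,
\[
G'\le-\tfrac34\|\nabla^3U\|^2+C\cE_0\,,\qquad
\left|G-\|\nabla^3U\|^2\right|\le\tfrac12\|\nabla^3U\|^2+C\cE_0\,,
\]
and \eqref{e:G} follows.
\end{proof}

\begin{Lem}\label{l:cont}
A smooth solution on a bounded interval $[0,\tau_2)$ with $X\le1$ extends smoothly beyond $\tau_2$.
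\end{Lem}

\begin{proof}
The metrics $h(\tau)$ are uniformly equivalent, and every $\cE_k$ is bounded by Lemma \ref{l:high}. The Sobolev inequalities $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$ for functions hold uniformly on the interval. Applied to the functions $|\nabla^jU|$, they bound all covariant derivatives of $U$, and so of $h'$. Thus $(h,B,u,v)$ converges smoothly as $\tau\to\tau_2$ to a solution of \eqref{e:con}. Developing this limit extends the solution. The extension is smooth because \eqref{e:flow} determines all time derivatives at $\tau_2$.
\end{proof}

\subsection{The proof of Theorem \ref{t:tight}}

We will use the facts (A1)--(A3) about neck metrics from Lemma \ref{l:neck}.

\begin{proof}
(of Theorem \ref{t:tight}.)

\noindent{\bf Step 1: The two sides hardly move.} By (C1) and (A2), we have $X\le C\delta^{3/4}$ and $|U|\le C\sqrt W$ on $P$. By (C3), both $u$ and the logarithm of the length of any vector change by at most $C\delta^2$ on $P$. This gives (T1).

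Next, \eqref{e:parts} gives $b'\le-b$, so $b\le e^{-\tau}$. Therefore
\[
(\|u\|^2)'\le2\|u\|\,\|v\|+e^{-\tau}\|u\|^2\,.
\]
The area of $\Sigma$ is bounded by Gauss--Bonnet, so $\|u\|\le C\delta$ at $\tau=0$. Since $\|v\|\le\sqrt W$, condition (C3) yields
\begin{equation}\label{e:L2}
\|u\|\le C\delta\quad\text{on }[0,\tau_1]\,.
\end{equation}

\noindent{\bf Step 2: $u$ becomes almost harmonic.} Define
\begin{align*}
F&=\int\left((\Delta u)^2-v\Delta u+\tfrac12v^2+|\nabla v|^2+|B|^2\right),\\
D&=\int\left((\Delta u-v)^2+|\nabla v|^2+|B|^2\right).
\end{align*}
Then $F$ is comparable to $\|\Delta u\|^2+\|v\|^2+\|\nabla v\|^2+\|B\|^2$. By \eqref{e:diff}, $(\Delta u)'=\Delta v+Q_1$. Up to errors bounded by $CX\sqrt{F\cE_1}$, we have
\begin{align*}
\left(\|\Delta u\|^2+\|\nabla v\|^2+\|B\|^2\right)'&=-2\|\nabla v\|^2-2\|B\|^2\,,\\
\Big(\int\left(\tfrac12v^2-v\Delta u\right)\Big)'&=\|\nabla v\|^2-\|\Delta u-v\|^2\,.
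\end{align*}
Hence $F'\le-D+CX\sqrt{F\cE_1}$.

To compare $D$ with $F$, let $\Pi$ be the orthogonal projection onto the eigenfunctions of $-\Delta$ with eigenvalues $\lambda_0=0$ and $\lambda_1$. By (A1) and \eqref{e:L2},
\begin{align*}
\|v\|&\le\|v-\Pi v\|+\|\Pi(v-\Delta u)\|+\|\Pi\Delta u\|\\
&\le C\|\nabla v\|+\|v-\Delta u\|+C\delta W\,.
\end{align*}
Thus $F\le C\,(D+\delta^2W^2)$. Using $W\le\delta$ and $X^2\cE_1\le C\delta^3W$, we conclude that
\[
F'\le-cF+C\delta^2W^2+CX^2\cE_1\le-cF+C\delta^3W\,.
\]
By \eqref{e:lip} and (C1), the width changes slowly:
\begin{equation}\label{e:slow}
W(s)\le e^{\sqrt\delta\,(\tau-s)}\,W(\tau)\quad\text{for }s\le\tau\,.
\end{equation}
Also $F(0)\le C\delta^2W(0)$. Gronwall's inequality and \eqref{e:slow} now give
\begin{equation}\label{e:F}
F\le C\,(e^{-c\tau}+\delta)\,\delta^2W\,,
\end{equation}
which contains (T3).

\noindent{\bf Step 3: The remaining bounds.} By \eqref{e:eq}, \eqref{e:L2} and \eqref{e:F}, we have $\cE_0\le C\delta^2W$. Insert this in \eqref{e:G} and apply Gronwall's inequality with \eqref{e:slow} once more. This gives $G\le C\delta^2W$, and so $\cE_3\le C\delta^2W$. Then (A2) bounds $|U|+|\nabla U|$ by $C\delta$, and (A3) bounds the oscillation of $u$ by $C\delta$. Since $u$ changes sign, this completes the proof of (T2).
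\end{proof}

\subsection{Admissible data}

\begin{Lem}\label{l:data}
There is a constant $\Lambda$ so that admissible data exist for all small $\delta$. They can be chosen with $v=0$, $B=0$ and $h=e^{2\varphi}h^s$, where $h^s$ is hyperbolic, $\|u\|_{C^k}\le C_k\delta$ and $\|\varphi\|_{C^k}\le C_k\delta^2$.
\end{Lem}

\begin{proof}
Using Fenchel--Nielsen coordinates, choose hyperbolic metrics $h^s$ on $\Sigma$ for which $\gamma$ is a geodesic of length $s$, and which converge to $h_\infty$ on compact subsets of $\Sigma\setminus\gamma$ as $s\to0$. Let $x$ be the signed distance to $\gamma$, positive on $\Sigma_+$. Fix a smooth function $\chi:\mathbb R\to[-1,1]$ equal to $\pm1$ when $\pm x\ge1$, and put $u=\delta\,\chi(x)$. For small $s$ the set $\{|x|\le1\}$ lies in the collar of $\gamma$, misses $P$, and has area at most $Cs$.

With $v=0$ and $B=0$, the second constraint is trivial. The first becomes
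\[
-\Delta_{h^s}\varphi+e^{2\varphi}=1+|du|^2_{h^s}\,.
\]
Constants serve as sub- and supersolutions, so there is a smooth solution with $0\le\varphi\le C\delta^2$. Elliptic estimates on the universal cover give $\|\varphi\|_{C^k}\le C_k\delta^2$, uniformly in $s$.

Thus $U=(du,0,0)$ and its first three derivatives are bounded by $C\delta$ and are supported on a set of area at most $Cs$. Also $s\le W\le2s$. This determines $\Lambda$ independently of $\delta$ and $s$. The other conditions in Definition \ref{d:adm} hold once $s$ is small compared with $\delta^9$.
\end{proof}

\section{The geometry of the spacetime}\label{s:geom}

From now on the solution is global and controlled, so (T1)--(T3) and \eqref{e:decay} hold for all $\tau\ge0$.

\subsection{Curvature}

Write $\bg=\tilde g+e^{2u}d\theta^2$ with $\tilde g=e^{-2u}g$. The curvature components of $\bg$ that involve the circle direction are, up to sign, those of
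\[
Z=e^{-u}\,\mathrm{Hess}_{\tilde g}\,e^u=\mathrm{Hess}_g\,u+3\,du\otimes du-g(du,du)\,g\,,
\]
where $du$ is here the spacetime differential. The vacuum equations say that $Z$ is trace-free and equals $\Ric_{\tilde g}$. Since $\tilde g$ is three-dimensional, $Z$ determines all of the curvature, and
\begin{equation}\label{e:kre}
R_{abcd}R^{abcd}=8\,e^{4u}\,g(Z,Z)\,.
\end{equation}
In a $g$-orthonormal frame $n,e_1,e_2$, the components of $t^2\,\mathrm{Hess}_g\,u$ of types $(n,n)$, $(n,e_i)$ and $(e_i,e_j)$ are
\begin{equation}\label{e:hess}
\Delta u-(2+b)v\,,\qquad \nabla v-(I+B)\nabla u\,,\qquad \nabla^2u-v\,(I+B)\,.
\end{equation}

\begin{proof}
(of Theorem \ref{t:main}, parts (1) and (4).)
The bounds on $u$ and on the curvature follow from (T2) and \eqref{e:hess}.

The slices of $\bg$ have lapse $N=e^{-u}$. Their shape operator is
\begin{equation}\label{e:shape}
t^{-1}e^u\,\big((I+B-vI)\oplus v\big)\,,
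\end{equation}
which is at least $-C\delta/t$. The spatial gradient of $\log N$ has length at most $C\delta/t$. Consider a future causal geodesic with affine parameter $s$. Let $p=N\,dt/ds$ be the normal component of its velocity and $V$ the tangential part, so $|V|\le p$. If $k$ is the second fundamental form, then
\[
\frac{dp}{ds}=-k(V,V)-p\,V(\log N)\le\frac{C\delta\,p^2}{t}\,.
\]
Hence $p=O(t^{C\delta})$, and $ds/dt=N/p$ is not integrable in $t$ when $C\delta\le1$. The slices are compact, so this proves completeness.

For (4), take $\tau$ so large that $e^{-c\tau}\le\delta$ in (T3). By \eqref{e:hess} and (T2),
\[
t^4g(Z,Z)=|\nabla^2u|^2-2w+\rho\,,\qquad
|\rho|\le C\delta\left(|\Delta u|+|v|+|\nabla v|+|U|^2\right).
\]
We have $\|w\|\le C\delta^2\sqrt W$. So (T2) and (T3) give $\int w|\rho|\le C\delta^{9/2}W$.

Next, multiply the Bochner formula by $w$ and integrate:
\begin{align*}
\int w\,|\nabla^2u|^2&=-\tfrac12\int|\nabla w|^2+\int\Delta u\,\dv(w\nabla u)-\int Kw^2\\
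&\le C\delta^{9/2}W+\tfrac32\int w^2\,.
\end{align*}
Here we used $|\dv(w\nabla u)|\le C\delta w$ and (T3). Combining these bounds with \eqref{e:hopf}, we get
\[
\int w\,t^4g(Z,Z)\le-\tfrac12\int w^2+C\delta^{9/2}W\le-c\,\delta^4W\,.
\]
As $\int w\le C\delta^2W$, there is a point where $t^4g(Z,Z)\le-c\,\delta^2$. Now apply \eqref{e:kre}.
\end{proof}

\subsection{The two limits}

\begin{proof}
(of Theorem \ref{t:main}, part (3).)
By (A2) and (T2), we have $|U|\le C_R\sqrt W$ within distance $R$ of $P$. This bound is integrable in $\tau$ by \eqref{e:decay}. Thus $K\to-1$ on these neighborhoods, and $u$ tends to constants $u_\pm$ on the two sides. Their signs are given by (T1).

Write $h=e^{2\varphi}h_*$ with $h_*$ hyperbolic. By the proof of Lemma \ref{l:neck}, $\varphi$ is bounded and $\gamma$ is the only simple closed geodesic of $h_*$ that gets short. So any sequence of times tending to infinity has a subsequence along which $h_*$, based in $P_\pm$, converges to a complete hyperbolic metric of finite area on $\Sigma_\pm$; see chapter IV of \cite{Hu}. We have $\Delta_{h_*}\varphi=-1-Ke^{2\varphi}$. Hence $\varphi$ subconverges in $C^1_{loc}$ to a bounded solution of $\Delta\varphi=e^{2\varphi}-1$, and this solution is zero by the Omori--Yau maximum principle.

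To see that the limit does not depend on the subsequence, fix an essential non-peripheral closed curve in $\Sigma_\pm$. Its $h$-geodesic representative meets $P$ and has bounded length by (C2). It therefore stays a bounded distance from $P$, and the logarithmic derivative of its length is $O(\sqrt W)$. So all of these lengths converge as $\tau\to\infty$, and they determine the limit.
\end{proof}

\subsection{Slices of constant mean curvature}

We need three standard facts about a globally hyperbolic spacetime with closed slices. Mean curvature is taken to be positive for expanding slices.
\begin{itemize}
\item If one slice has mean curvature greater than a constant $H$ and a later slice has mean curvature less than $H$, then there is a smooth spacelike Cauchy hypersurface between them with mean curvature $H$, \cite{Ge}.
\item If $\Ric\ge0$ on timelike vectors, then closed Cauchy hypersurfaces of non-zero constant mean curvature are unique, are ordered by their mean curvature, and locally foliate, \cite{MT}.
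\item Fix a time function with lapse $N$ and unit normal $n$, and let $\nu$ be the unit normal of a closed spacelike hypersurface of constant mean curvature $H$. Then $|\langle\nu,n\rangle|$ is bounded in terms of $H$, the oscillation of the time function on the hypersurface, and bounds for $N$, $1/N$, $dN$, $\Ric$ and the first two covariant derivatives of $n$, measured in frames adapted to $n$. This is theorem 3.1 of \cite{Bar}. It comes from the maximum principle and involves no injectivity radius.
\end{itemize}

\begin{proof}
(of Corollary \ref{c:cmc}.)
By \eqref{e:shape}, the slice at time $t$ has mean curvature $e^u(2+b-v)/t=(2+O(\delta))/t$. So the slices at times $T/2$ and $2T$ are barriers for $H=2/T$. This gives the foliation, with $M_T\subset\{T/2\le t\le2T\}$.

Apply the third fact to the metric $T^{-2}\bg$ and the time function $t/T$. The required bounds involve only $u$, $U$, $\nabla U$ and $U'$. They are uniform in $T$ by (T2) and \eqref{e:flow}. Thus the tilt of $M_T$ is uniformly bounded, and the curvature bound follows from Theorem \ref{t:main}(1).

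Bounded tilt also shows that $M_T$, viewed as a graph over $M$, is uniformly bi-Lipschitz to the product metric $T^2h(\log T)+d\theta^2$. The bound on the area of the torus follows from Theorem \ref{t:main}(2). The same estimate together with (A4) gives \eqref{e:diam} for large $T$.

The argument applies equally to $g$, whose slices have mean curvature $(2+b)/t$ and which has $\Ric_g=2\,du\otimes du\ge0$. Its leaves are uniformly bi-Lipschitz to $T^2h(\log T)$. Since $W\to0$, they contain essential annuli whose moduli tend to infinity, and the last claim follows.
\end{proof}

\appendix

\section{Comparing energy and width}\label{a:eq}

We use the collar lemma and the thick-thin decomposition from chapter 4 of \cite{Bu}. We also use the following theorem of Schoen, Wolpert and Yau, \cite{SWY}. On a closed hyperbolic surface of genus $m$, and for $1\le j\le2m-3$, the eigenvalue $\lambda_j$ is comparable to the least total length of disjoint simple closed geodesics that cut the surface into $j+1$ pieces. Moreover $\lambda_{2m-2}$ has a positive lower bound. The constants depend only on $m$.

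\begin{Lem}\label{l:neck}
Let $h$ be a neck metric, $Y$ a tensor and $f$ a function. Write $\|Y\|_{H^2}^2=\sum_{j\le2}\|\nabla^jY\|^2$. Then:
\begin{enumerate}
\item[(A1)] $\lambda_1\le CW$ and $\lambda_2\ge c$.
\item[(A2)] $|Y|\le CW^{-1/2}\|Y\|_{H^2}$ everywhere, and $|Y|\le C_R\|Y\|_{H^2}$ within distance $R$ of $P$.
\item[(A3)] $\max f-\min f\le CW^{-1/2}\|df\|_{H^2}$.
\item[(A4)] $c\log(1/W)\le\diam(\Sigma,h)\le C\log(1/W)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $h=e^{2\varphi}h_*$ with $h_*$ hyperbolic. The maximum principle gives $\frac12\le e^{-2\varphi}\le\frac32$. In particular, the $h_*$-geodesic homotopic to $\gamma$ has length $\ell$ comparable to $W$.

The metrics $h_*$ and $h_\infty$ are uniformly equivalent on $P$. So short loops at a fixed interior point of $P_\pm$ are contractible, and the injectivity radius of $h_*$ at that point is at least $c$. On a hyperbolic surface, $\log\sinh\inj$ is $1$-Lipschitz. Hence $\inj\ge c_R$ within distance $R$ of $P$. A closed geodesic that misses $P$ lies in the annulus $A$ and is homotopic to a multiple of $\gamma$. Therefore all other closed geodesics have length at least $c$. Cutting $\Sigma$ into three pieces requires one of these, so \cite{SWY} gives (A1) for $h_*$, and hence for $h$.

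The standard collar of the short geodesic has the metric
\begin{equation}\label{e:collar}
dx^2+\ell^2\cosh^2x\,dy^2\,,\qquad y\in\mathbb R/\mathbb Z\,,
\end{equation}
where $|x|<\log(1/\ell)+O(1)$. Outside the collar we have $\inj\ge c$, so the two components of its complement have bounded diameter. This gives (A4). It also shows that the unit $h$-ball $B_1(z)$ has area at least $c\,\ell\cosh x$ when $z$ is in the collar, and at least $c$ otherwise.

We claim that
\begin{equation}\label{e:sob}
|Y(z)|^2\le C\,\|Y\|^2_{H^2}\,/\Area B_1(z)\,.
\end{equation}
A unit ball $\tilde B_1$ about a lift of $z$ to the universal cover is uniformly bi-Lipschitz to a Euclidean disk. The inclusions $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$, applied to $|\nabla Y|$ and $|Y|$, bound $|Y(z)|$ by the $H^2$ norm of the lift of $Y$ on $\tilde B_1$. If some point has $q$ lifts in $\tilde B_1$, then every point of $B_1(z)$ has at least $q$ lifts in the concentric ball of radius three. So $q\le C/\Area B_1(z)$, which proves \eqref{e:sob} and hence (A2).

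Finally, \eqref{e:sob} gives $|df|\le C\,(\ell\cosh x)^{-1/2}\|df\|_{H^2}$ in the collar, and $|df|\le C\|df\|_{H^2}$ outside it. The function $(\cosh x)^{-1/2}$ is integrable on $\mathbb R$, so (A3) follows.
\end{proof}

\begin{proof}
(of Proposition \ref{p:eq}.)
Expanding $f$ in eigenfunctions gives
\[
\int|\nabla f|^2\le\lambda_1\|f\|^2+\lambda_2^{-1}\|\Delta f\|^2\,.
\]
With (A1), this is the upper bound in \eqref{e:eq}.

For the two lower bounds we may replace $h$ by $h_*$. The cover of $(\Sigma,h_*)$ associated with $\gamma$ is the cylinder \eqref{e:collar} with $x\in\mathbb R$. The neck $A$ lifts homeomorphically to an essential annulus $\tilde A$ in this cylinder. Let $I_y$ be the intersection of $\tilde A$ with a line on which $y$ is constant. Since the line joins the two ends of the cylinder, $I_y$ contains an arc joining the two boundary circles of $\tilde A$. As $f$ is a $\delta$-sweepout, $\int_{I_y}|f_x|\,dx\ge\delta$. For $q=2$ and $q=4$, H\"older's inequality gives
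\[
\delta^q\le\Big(\int_{I_y}|f_x|^q\cosh x\,dx\Big)\Big(\int_{\mathbb R}(\cosh x)^{-1/(q-1)}\,dx\Big)^{q-1}.
\]
The last factor is a finite constant. Multiply by $\ell$ and integrate in $y$ to get $\int_A|\nabla f|^q\ge c\,\delta^q\ell$. Since $\ell$ is comparable to $W$, this completes the proof.
\end{proof}

\end{document}
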